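\documentclass{amsart}
\usepackage{amsfonts, amssymb, amsmath, amsthm, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\uZ}{\underline{Z}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[Controllability of the Einstein equations from infinity]{A singular Morawetz estimate and\\ exact controllability of the Einstein equations\\ from anti-de Sitter infinity}
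\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $(3+1)$-dimensional Einstein vacuum equations with negative cosmological constant are exactly controllable from conformal infinity near anti-de Sitter space. Any two small, conformally regular data sets are slices of one asymptotically anti-de Sitter vacuum spacetime, separated by any prescribed time $T>\pi$. This fails for $T<\pi$. No symmetry or analyticity is assumed. The main obstacle is that some light rays travel inside the conformal boundary and never cross it. We overcome it with a Morawetz multiplier that blows up at the boundary, which yields an observability estimate for the Bianchi equations that is uniform under perturbations keeping the boundary umbilic. As an application, every small data set lies in a global vacuum spacetime that is exactly anti-de Sitter outside a bounded time interval.
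\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is to steer solutions of the Einstein vacuum equations
\begin{equation}\label{einstein}
\Ric[\hat g]=-3\hat g
\end{equation}
in $3+1$ dimensions by acting on them only at infinity.

Let $\sigma$ be the round metric on $\Sph^3\subset\R^4$, let $y:=x_4$, and set
\[
\Sigma:=\{y\geq0\}\subset\Sph^3,\qquad \mc C:=[0,T]\times\Sigma,\qquad \Gamma:=[0,T]\times\pd\Sigma .
\]
The anti-de Sitter (AdS) metric is $y^{-2}g_0$, where $g_0:=-dt^2+\sigma$. We consider solutions $\hat g=y^{-2}g$ of \eqref{einstein} with $g$ close to $g_0$ up to the conformal boundary $\Gamma$.

\subsection{Background}

After a conformal rescaling, linear waves on AdS are governed by operators with a critically singular potential,
\begin{equation}\label{model}
\Box_{g_0}+\frac{\kappa(1-\kappa)}{y^2}+\text{lower-order terms}.
\end{equation}
Gravitational waves correspond to $\kappa=-1$, and in a wave gauge \eqref{einstein} is a quasilinear system with singularities of this strength. Its Dirichlet datum is the conformal class of the metric that $g$ induces on $\Gamma$. The initial-boundary value problem with this datum was solved by Friedrich \cite{Fr} and by Enciso and Kamran \cite{EK}.

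The control problem asks whether the boundary metric can be chosen so that a given initial state evolves into a given final state. In the AdS/CFT correspondence the boundary metric is the source of the stress tensor, so this is also the question of which bulk geometries can be prepared by real-time sources.

The states are the following.

\begin{definition}\label{D.data}
Let $\mc S=(\gamma,K,\mu)$ consist of a Riemannian metric, a symmetric $2$-tensor and a function on $\Sigma$. In the interior of $\Sigma$, put
\[
\hat\gamma:=y^{-2}\gamma,\qquad \hat K:=y^{-1}K-y^{-2}\mu\gamma ,
\]
and define, with all operations taken with respect to $\hat\gamma$,
\[
\hat E:=\Ric[\hat\gamma]+2\hat\gamma+(\tr\hat K)\hat K-\hat K^2,\qquad \hat B_{ij}:=\hat\epsilon_i{}^{kl}\hat\nabla_k\hat K_{lj}.
\]
We call $\mc S$ an \emph{admissible data set} if:
\begin{enumerate}[i)]
\item The vacuum constraints hold, that is, $\tr\hat E=0$ and $\hat B$ is symmetric.
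\item The covariant tensors $\hat E$ and $\hat B$ extend continuously by zero to $\pd\Sigma$.
\end{enumerate}
Its distance to the AdS data $(\sigma,0,0)$ is measured by
\[
\|\mc S\|_m:=\|\gamma-\sigma\|_{H^m(\Sigma)}+\|K\|_{H^{m-1}(\Sigma)}+\|\mu\|_{H^m(\Sigma)} .
\]
\end{definition}

The tensors $\hat E,\hat B$ are the electric and magnetic parts of the Weyl tensor. It is well known that this tensor vanishes on $\Gamma$ whenever $y^{-2}g$ solves \eqref{einstein} and $g\in C^3(\mc C)$, so condition ii) is necessary. Admissible data are plentiful: Proposition \ref{P.data} produces one from each small transverse traceless tensor on $\Sigma$.

\subsection{Some Existing Results}

In one space dimension, control from a critically singular endpoint was obtained by Gueye \cite{Gu}. Enciso, Shao and Vergara \cite{ESV} proved boundary observability for the flat analogue of \eqref{model} on a ball, for $-\frac12<\kappa<0$, and pointed out the connection with AdS. Jena and Shao \cite{JS} extended this to a class of convex domains, and Wei \cite{Wei} found the sharp time on the ball for all $\kappa<0$; see also \cite{HKT}. These results concern linear scalar equations. Moreover, as explained in \cite{JS}, the estimates of \cite{ESV,JS} do not imply controllability.

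For \eqref{einstein}, Holzegel and Shao \cite{HS1,HS2} proved unique continuation from the conformal boundary, near that boundary. Under dissipative boundary conditions, decay for the linearized equations was proved by Holzegel, Luk, Smulevici and Warnick \cite{HLSW} and by N\"utzi \cite{Nu}. Those decay estimates lose derivatives because of waves that travel along $\Gamma$. In physics, the preparation of bulk data by Euclidean sources was studied in \cite{MPR}, and it was found in \cite{BW} that only analytic data arise in that way.

Local boundary controllability is known for quasilinear wave equations in bounded domains; see, e.g., \cite{ZL}. There the equation is regular and unconstrained, and all rays leave the domain. We know of no earlier theorem on the controllability of \eqref{einstein} from conformal infinity.

\subsection{The Controllability Theorem}

As is usual when the control acts on the whole boundary, we construct the trajectory and read off the control as its trace. Our main result is the following; Theorem \ref{T.control} is a more precise version.

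\begin{theorem}\label{T.main}
Fix $T>\pi$ and an even integer $s\geq12$. There are $\ep_0,C>0$ with the following property. If $\mc S_0,\mc S_1$ are admissible and $\|\mc S_0\|_{s+4},\|\mc S_1\|_{s+4}\leq\ep_0$, then there is a Lorentzian metric $g\in H^s(\mc C)$ such that:
\begin{enumerate}[i)]
\item $\hat g=y^{-2}g$ solves \eqref{einstein} in $\{y>0\}$.
\item The first and second fundamental forms of $\{t=0\}$ and $\{t=T\}$ for $\hat g$ are $(\hat\gamma_0,\hat K_0)$ and $(\hat\gamma_1,\hat K_1)$, respectively.
\item $\|g-g_0\|_{H^s(\mc C)}\leq C(\|\mc S_0\|_{s+4}+\|\mc S_1\|_{s+4})$.
\end{enumerate}
\end{theorem}

The threshold $\pi$ is the time that light needs to cross AdS. It is sharp.

\begin{theorem}\label{T.sharp}
Let $0<T<\pi$. There is $\ep>0$ such that, for every $m$, there are admissible data $\mc S_0$ with $\|\mc S_0\|_m$ arbitrarily small for which no $g\in C^6(\mc C)$ with $\|g-g_0\|_{C^2}\leq\ep$ satisfies i) and ii) above with $\mc S_1=(\sigma,0,0)$.
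\end{theorem}

\begin{remark}
No relation between $\mc S_0$ and $\mc S_1$ is required. In particular, their masses and angular momenta need not agree.
\end{remark}

\begin{remark}
The regularity $s$ is arbitrary but finite, and $\ep_0$ depends on it. We do not treat $T=\pi$, large data, or controls supported on part of $\Gamma$.
\end{remark}

\subsection{Ideas of the Proof}

The boundary $\Gamma$ is totally geodesic for $g_0$, so null geodesics tangent to it stay in it forever. Hence the geometric control condition of \cite{BLR} fails for controls placed in $\{y<0\}$. On the round sphere, Lebeau observed that a hemisphere nevertheless controls scalar waves (see \cite{Zhu}). We need a statement of this kind that survives time-dependent perturbations of the metric, applies to a constrained system, and loses no derivatives. The proof has three parts.

First, we write \eqref{einstein} as a regular system for an $\mathfrak{so}(2,3)$-connection and a rescaled Weyl tensor. This is a version of Friedrich's conformal field equations \cite{Fr}, in the language of \cite{MM,BEG}. A closely related formulation appears in \cite{Nu}.

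Second, we prove an observability estimate for the Bianchi equations, uniformly over all metrics near $g_0$ for which $\Gamma$ is umbilic. This is the main new estimate. The adjoint system has a gauge freedom, which we remove with the linearized Cotton operator. At each dyadic frequency, what remains is a scalar wave equation, to which we apply a singular Morawetz inequality.

Third, we use a set-valued fixed point argument, as in \cite{FPZ}. The iterates do not solve \eqref{einstein}, so their boundaries are not umbilic and their Bianchi equations are inconsistent. We correct the metric to restore umbilicity, and we solve the Bianchi equations only modulo a complement of the divergence-free tensors. At a fixed point both errors vanish, by an argument in the spirit of Kuranishi \cite{Ku}.

\subsection{The Multiplier}

In \cite{ESV}, the normal part of the multiplier is $-y^{2\kappa}\nabla y$, and a Hardy inequality controls the singular terms that it creates. We follow that strategy with the endpoint power $y^{-1}$. Up to a small shift of $y$, our multiplier is
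\[
V=\theta^2\,\nabla\log(\theta/y),\qquad \theta(t):=\sin(\pi t/T).
\]
The function $y/\theta$ was used in \cite{HS1} for Carleman estimates near $\Gamma$. Here it is used globally, and with no exponential weight.

To see why $V$ is effective, note that $\ddot y=-y$ along null geodesics of $g_0$. Therefore
\[
\frac{d}{dt}\Big(\theta\dot\theta-\theta^2\frac{\dot y}{y}\Big)=\Big(\theta\frac{\dot y}{y}-\dot\theta\Big)^2+\Big(1-\frac{\pi^2}{T^2}\Big)\theta^2 .
\]
The convexity of the level sets of $y$ degenerates at $\Gamma$, but the factor $y^{-1}$ compensates for this exactly. For $T>\pi$, the last term is positive uniformly up to $\Gamma$.

\subsection{Global Spacetimes}

With reflecting boundary conditions, AdS is expected to be unstable \cite{BR}; Moschidis \cite{Mo} proved this for massless Vlasov matter. By contrast, a suitable boundary metric removes any small perturbation in finite time.

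\begin{corollary}\label{C.global}
Let $T,s,\ep_0$ be as in Theorem \ref{T.main}, and let $(\mc S_j)_{j\in\mathbb Z}$ be admissible with $\|\mc S_j\|_{s+4}\leq\ep_0$. Then there is $g\in H^s_{\mathrm{loc}}(\R\times\Sigma)$, uniformly close to $g_0$, such that $y^{-2}g$ solves \eqref{einstein} and induces $\mc S_j$ on $\{t=jT\}$ for all $j$. Moreover, every such $\mc S_0$ is induced by a solution with $g=g_0$ for $|t|\geq T$, and also by a solution that is $T$-periodic in time.
\end{corollary}

\subsection{Outline of the Paper}

Section \ref{S.prelim} sets up the field equations and their data. Section \ref{S.mult} contains the Morawetz inequality, and Section \ref{S.obs} the observability estimate. The results stated above are proved in Section \ref{S.control}.

\section{Preliminaries}\label{S.prelim}

This section collects the identities used later and translates Definition \ref{D.data} into the variables of the proof.

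\subsection{The Geometric Setting}

Fix an even $s\geq12$ and put $\mc M:=[0,T]\times\Sph^3$. Let $X_1,X_2,X_3$ be a left-invariant orthonormal frame on $\Sph^3$, with
\[
[X_i,X_j]=2\epsilon_{ijk}X_k,\qquad \nabla^\sigma_{X_i}X_j=\epsilon_{ijk}X_k .
\]
Unless another frame is specified, tensors are identified with their components in the frame $(\pd_t,X_i)$. The operator $\Delta:=X_kX_k$ acts on components and commutes with each $X_i$. We write $Xu=(X_iu)_i$ and $\pd u=(\pd_tu,Xu)$. A differential operator is \emph{spatial} if it contains no $\pd_t$. Indices $a,b,c,d,f$ run from $0$ to $3$, and $i,j,k,l,m,n$ from $1$ to $3$.

The space $H^m(\Sigma)$ consists of restrictions from $H^m(\Sph^3)$. Its dual $\dot H^{-m}$ consists of the elements of $H^{-m}(\Sph^3)$ supported in $\Sigma$. We fix an extension operator from $\Sigma$ to $\Sph^3$ that is bounded on every $H^m$ \cite{Ry}. Mixed spaces such as $L^2H^m$ are taken over $t\in[0,T]$. We use three standard facts, for integers $m\geq0$.

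\begin{enumerate}[(F1)]
\item If $u\in H^{m+1}(\Sigma)$ vanishes on $\pd\Sigma$, then $\|u/y\|_{H^m}\lesssim\|u\|_{H^{m+1}}$.
\item There is an operator $\mc P$ on differential forms, bounded from $H^m(\Sigma)$ to $H^{m+1}(\Sigma)$, with $d\mc P+\mc Pd=1$ in degrees $1$ and $2$ \cite{CMc}.
\item There is an operator $\mc G$, bounded from $H^m(\Sigma)$ to $H^{m+1}(\Sigma)$, such that $\mc Gu=0$ and $d(\mc Gu)=u\,dy$ at points of $\pd\Sigma$ when $u\in H^1$.
\end{enumerate}
For (F3), solve $\pd_yv+(1-\Delta_{\Sph^2})^{1/2}v=u$, $v|_{y=0}=0$, in a collar, and cut off.

\subsection{Divergence and Curl}

Let $\mathbb E$ be the space of complex symmetric trace-free $3\times3$ matrices. For a vector field $v$, put $(\ms Cv)_i:=\epsilon_{ikl}X_kv_l$. On matrices, $\ms C$ acts on the first index. The covariant divergence and symmetrized curl of an $\mathbb E$-valued field on $(\Sph^3,\sigma)$ are
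\begin{equation}\label{divcurl}
(\dv Q)_j=X_kQ_{kj},\qquad (\curl Q)_{ij}=(\ms CQ)_{ij}-\tfrac12\epsilon_{ijm}(\dv Q)_m-3Q_{ij}.
\end{equation}
The first two terms of $\curl Q$ form the symmetric part of $\ms CQ$, so $\curl$ is formally self-adjoint. We write $\curl=S_kX_k-3$ and $\dv=U_kX_k$, with constant matrices $S_k,U_k$. We also define
\[
\mc K:=\curl\big[(2\curl+1)^2+\Delta-1\big],
\]
which is a form of the linearized Cotton operator.

\begin{lemma}\label{L.alg}
The following hold.
\begin{enumerate}[i)]
\item $\mc K$ is formally self-adjoint, $[\curl,\mc K]=0$, $\dv\mc K=0$, and $\mc K\dv^*=0$.
\item $(\curl+2)^2=1-\Delta+\mc L\dv$, where $\mc L$ is a first-order operator with constant coefficients in the frame $X_i$.
\item There is an operator $\mc R$, bounded from $H^m(\Sigma)$ to $H^{m+1}(\Sigma)$ for all $m\geq-1$, with $\dv\mc R=1$. Thus $\Pi:=1-\mc R\dv$ projects $H^m(\Sigma;\mathbb E)$, $m\geq0$, onto the divergence-free fields, and $\Pi\mc R=0$.
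\item If $\phi\in\dot H^{-s}$ and $\mc R^*\phi=0$, then $\|\phi\|_{H^{-s}}\lesssim\|\mc K\phi\|_{H^{-s-3}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On vector fields and functions, the commutation relations give
\[
\dv\ms C=2\dv,\qquad \ms C\operatorname{grad}=2\operatorname{grad},\qquad (\ms C-1)^2+\Delta-1=\operatorname{grad}\dv .
\]
With \eqref{divcurl}, the first of these yields $\dv\curl=(\frac12\ms C-1)\dv$. Hence
\[
\dv\mc K=(\tfrac12\ms C-1)\operatorname{grad}\dv\dv=0 .
\]
The rest of i) follows because $\Delta$ commutes with $\curl$. For ii), apply the formula $\curl+2=\ms C-1-\frac12\epsilon\dv$ twice and use the same identities.

For iii), extend a given vector field to $\Sph^3$. The kernel of $\dv^*$ consists of the conformal Killing fields. It is finite-dimensional, and no nonzero element vanishes on $\{y<0\}$. So a finite-rank correction, smooth and supported in $\{y<0\}$, makes the extension orthogonal to this kernel. Apply $\dv^*(\dv\dv^*)^{-1}$, where $\dv\dv^*$ is elliptic, and restrict to $\Sigma$.

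For iv), we use the exactness of the conformal deformation complex \cite{AH,Be}: on a Euclidean ball, every transverse traceless tensor in $H^s$ is the linearized Cotton tensor of a field in $H^{s+3}$, with a corresponding bound. Extending that field with compact support gives a transverse traceless extension to $\R^3$. Being transverse traceless is conformally invariant, up to a weight. So, by stereographic projection, for each $Q\in H^s(\Sigma)$ the field $\Pi Q$ has a divergence-free extension $\tilde Q$ to $\Sph^3$ with $\|\tilde Q\|_{H^s}\lesssim\|Q\|_{H^s}$.

On divergence-free fields on $\Sph^3$, ii) gives $\mc K=3\curl(\curl^2-1)$, and the Weitzenb\"ock formula gives $\curl^2=\nabla^*\nabla+3$. Hence $\tilde Q=\mc KQ'$ with $\|Q'\|_{H^{s+3}}\lesssim\|Q\|_{H^s}$. Now iv) follows from $\ip\phi Q=\ip\phi{\Pi Q}=\ip{\mc K\phi}{Q'}$.
\end{proof}

\subsection{The Field Equations}

Give $\R^{2,4}$ the inner product of signature $(--++++)$, and set
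\[
Z(t,x):=(\cos t,\sin t,x),\qquad I:=(0,0,0,0,0,1).
\]
Then $\ip ZZ=0$, $\ip IZ=y$ and $\ip{dZ}{dZ}=g_0$. Our first unknown is a one-form $A$ on $\mc C$, always small in $C^1$, with values in the skew endomorphisms of $\R^{2,4}$ that annihilate $I$. Put
\[
D:=d+A,\qquad F:=dA+A\wedge A,\qquad g(v,w):=\ip{D_vZ}{D_wZ}.
\]
The map $v\mapsto D_vZ$ is an isometry onto $Z^\perp/\R Z$. Let $e_a$ be the $g$-orthonormal frame for which the vectors $Z_a:=D_{e_a}Z$ agree with $\pd_tZ,X_iZ$ modulo $Z$. Its coframe $e^a$ is affine in $A$. Let $\uZ$ be the null vector orthogonal to the $Z_a$ with $\ip Z\uZ=1$. As $D$ preserves the inner product,
\begin{equation}\label{frame}
DZ=e^aZ_a,\qquad DZ_a=\omega^b{}_aZ_b-e_a^\flat\,\uZ-P_aZ,\qquad D\uZ=P^aZ_a
\end{equation}
for some one-forms $\omega_{ab}=-\omega_{ba}$ and $P_a$. Since $\ip Z{Z_b}=0$, the forms $\omega_{ab}$ are smooth functions of $(t,x,A)$ and contain no derivatives of $A$. They define a metric connection $\nabla$, with torsion $\Theta^a$ and curvature $R^b{}_a$. Differentiating \eqref{frame} gives
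\begin{equation}\label{structure}
FZ=\Theta^aZ_a+(e^a\wedge P_a)Z,\qquad \ip{FZ_a}{Z^b}=R^b{}_a+e_a^\flat\wedge P^b+P_a\wedge e^b .
\end{equation}
Write $y_a:=\ip I{Z_a}=e_a(y)$ and $\rho:=\ip I\uZ$. From $DI=0$ and $\ip II=1$,
\begin{equation}\label{parallel}
\nabla y_a=-\rho\,e_a^\flat-yP_a,\qquad y^ay_a+2\rho y=1 .
\end{equation}

The second unknown is a tensor $W$ with the algebraic symmetries of a Weyl tensor. We encode it, in the frame $e_a$, by
\begin{equation}\label{Q}
Q_{ij}:=W_{0i0j}+\tfrac {\mathrm i}2\epsilon_{ikl}W_{kl0j}\in\mathbb E .
\end{equation}
Hodge duality acts on $Q$ as multiplication by $\pm\mathrm i$, so proper Lorentz transformations act complex-linearly. Set $\hat Z_a:=Z_a-y^{-1}y_aZ$ and
\[
\Xi_{ab}:=y\,\hat Z_a\wedge\hat Z_b=\iota_I(Z\wedge Z_a\wedge Z_b),
\]
where $(u\wedge v)w=\ip vwu-\ip uwv$. The $\Xi_{ab}$ are independent of $A$, are smooth up to $\Gamma$, and annihilate $I$ and $Z$. Define
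\[
W^{ab}:=\tfrac12W^{ab}{}_{cd}\,e^c\wedge e^d,\qquad \mc W(A,Q):=\tfrac12W^{ab}\,\Xi_{ab},\qquad \Omega:=F-\mc W(A,Q).
\]
The equations to be solved are $\Omega=0$ and $J_{bcd}:=\nabla^aW_{abcd}=0$.

We split the second equation with respect to $t$. Let $n_0$ be the future unit normal of the slices, and let $n_i$ be obtained from $X_i$ by the Gram--Schmidt process for $g$. Put
\begin{equation}\label{L}
L_a:=n_a/n_0(t),\qquad\text{so that}\qquad L_0=\pd_t+b_0^jX_j,\quad L_k=X_k+b_k^jX_j .
\end{equation}
Let $M\in GL(\mathbb E)$ convert \eqref{Q} from the frame $e_a$ to the frame $n_a$. In the latter frame, set $\ms J_{bj}:=-J_{b0j}-\frac {\mathrm i}2\epsilon_{jmn}J_{bmn}$, and let $\nabla_aQ$ denote the matrix encoding $\nabla_{n_a}W$. Using $W_{klmn}=-\epsilon_{kli}\epsilon_{mnj}W_{0i0j}$, one finds
\[
\ms J_{0j}=\nabla_kQ_{kj},\qquad \ms J_{ij}=\nabla_0Q_{ij}-\mathrm i\,\epsilon_{ikl}\nabla_kQ_{lj}.
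\]
The antisymmetric part of $\ms J_{ij}$ is $-\frac {\mathrm i}2\epsilon_{ijm}\ms J_{0m}$. So $J$ is algebraically equivalent to
\[
\mc B_AQ:=(\mc E_AQ,\mc D_AQ):=n_0(t)^{-1}\big(M^{-1}\ms J_{(ij)},\,\ms J_{0j}\big).
\]
In terms of the components \eqref{Q} in the frame $e_a$, these operators have the form
\begin{equation}\label{bianchi}
\begin{split}
\mc EQ&=L_0Q-\mathrm iM^{-1}S_kM(L_kQ)+3\mathrm iQ+c_1Q,\\
\mc DQ&=U_kM(L_kQ)+c_2Q .
\end{split}
\end{equation}
Here $b$, $M-1$, $c_1$, $c_2$ are smooth functions of $(t,x,A)$ that vanish for $A=0$. In particular, $\mc B_0=(\pd_t-\mathrm i\curl,\dv)$.

\begin{proposition}\label{P.id}
Let $A$ and $Q$ be of class $C^2$.
\begin{enumerate}[i)]
\item $D\mc W=\mc J+O(|Q||\Omega|)$, where the three-form $\mc J$ is a bounded linear function of $\mc B_AQ$. Where $y>0$, the pullback of $\mc J$ to a slice vanishes if and only if $\mc D_AQ=0$. The pullback of the error involves only the pullback of $\Omega$.
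\item With $\mc E=\mc E_A$ and $\mc D=\mc D_A$, we have pointwise
\[
|\dv\mc EQ|\lesssim\|A\|_{C^1}(|\mc EQ|+|X\mc EQ|)+|\mc DQ|+|\pd\mc DQ|+\|Q\|_{C^1}|\Omega| .
\]
\item If $\Omega=0$, then $\hat g=y^{-2}g$ solves \eqref{einstein}.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $FZ=\Omega Z$, \eqref{structure} shows that $\Theta$ and the antisymmetric part of $P$ are $O(|\Omega|)$.

The first Bianchi identities for $W$ and its dual read $W^{ab}\wedge e_a^\flat=0$ and $W^{[ab}\wedge e^{c]}=0$. So when $W^{ab}\,Z\wedge Z_a\wedge Z_b$ is differentiated using \eqref{frame}, only $dW^{ab}$ and the terms containing $\omega$ survive. As $DI=0$, we get
\[
D\mc W=\tfrac12\big(\tfrac12\nabla_fW^{ab}{}_{cd}\,e^f\wedge e^c\wedge e^d+W^{ab}{}_{cd}\,\Theta^c\wedge e^d\big)\Xi_{ab}.
\]
Let $\mc J$ be the contribution of the first term. The left and right duals of $W$ coincide, so the Hodge dual of this three-form is, up to sign, the dual of $J_f{}^{ab}$ in the indices $ab$. The $\Xi_{ab}$ with $a<b$ are linearly independent for $y>0$. This proves i).

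For ii), note that $\nabla^bJ_{bcd}=\frac12[\nabla^b,\nabla^a]W_{abcd}$. The torsion contributes $O(|\nabla W||\Omega|)$. By \eqref{structure}, up to $O(|\Omega|)$ the curvature is an algebraic curvature tensor $R'$, namely $yW$ plus a Kulkarni--Nomizu product of $g$ with a symmetric tensor $P'$. Its Ricci tensor does not contribute, since $W_{abcd}$ is antisymmetric in $ab$. What remains is a multiple of the part of $R'^{abf}{}_cW_{abfd}$ antisymmetric in $cd$. This vanishes, because $W^{abf}{}_cW_{abfd}$ and $P'^{af}W_{acfd}$ are symmetric. Hence $|\nabla^bJ_{bcd}|\lesssim\|Q\|_{C^1}|\Omega|$.

On the other hand, $\nabla^bJ_{bcd}$ is encoded by $-\nabla_0\ms J_{0j}+\nabla_i\ms J_{ij}$. This is a first-order expression in $(\mc EQ,\mc DQ)$ whose coefficients are smooth functions of $(t,x,A,\pd A)$. The part acting on $\mc EQ$ is spatial, and it equals $\dv$ when $A=0$. This gives ii).

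For iii), let $Y:=y^{-1}Z-I$ and $\hat e^a:=y^{-1}e^a$. Then $(Y,\hat Z_a)$ is an orthonormal frame of $I^\perp$, with $\ip YY=-1$, and
\begin{equation}\label{physical}
DY=\hat e^a\hat Z_a,\qquad D\hat Z^a=\hat\omega^{ba}\hat Z_b+\hat e^aY .
\end{equation}
If $\Omega=0$, then $FY=0$, so $\hat\omega$ is the Levi-Civita connection of $\hat g$. Computing $F\hat Z^a$ gives $\hat R^{ab}+\hat e^a\wedge\hat e^b=yW^{ab}$, whose trace is \eqref{einstein}.
\end{proof}

\subsection{Data Sets}

Let $a$ be the pullback of $A$ to a slice. The pullback of $\mc W$ depends only on $a$ and $Q$, and we denote it by $\mc W(a,Q)$. We write $\mc D_a$ for $\mc D_A$ when $A(\pd_t)=0$ on the slice.

\begin{definition}\label{D.state}
A \emph{state} at time $t$ is a pair $(a,Q)$ on $\{t\}\times\Sigma$ that satisfies $da+a\wedge a=\mc W(a,Q)$.
\end{definition}

By $DF=0$ and Proposition \ref{P.id} i), every state satisfies $\mc D_aQ=0$. By \eqref{physical}, the fundamental forms of a slice are
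\begin{equation}\label{induced}
\hat\gamma(v,w)=\ip{D_vY}{D_wY},\qquad \hat K(v,w)=\ip{D_v\ms n}{D_wY},
\end{equation}
where $\ms n$ is the future unit vector orthogonal to $I$, $Y$ and $DY(T\Sigma)$. They depend only on $a$, and we say that the state \emph{induces} them.

\begin{proposition}\label{P.data}
Fix a time $t$.
\begin{enumerate}[i)]
\item If $\mc S$ is admissible and $\|\mc S\|_{s+4}$ is small, then $(\hat\gamma,\hat K)$ is induced by a state with $\|(a,Q)\|_{H^{s+1}}\lesssim\|\mc S\|_{s+4}$.
\item Let $m\geq s+4$, and let $q\in H^m(\Sigma;\mathbb E)$ be small and divergence-free. Then there is a state with $\|a\|_{H^m}\lesssim\|q\|_{H^m}$, $\Pi Q=q$ and $\|Q-q\|_{H^m}\lesssim\|q\|_{H^m}^2$. It induces an admissible data set with $\|\mc S\|_m\lesssim\|q\|_{H^m}$.
\end{enumerate}
\end{proposition}

\begin{proof}
i) Over $\{y>0\}$, form the orthogonal sum $\R Y\oplus\R\ms n\oplus(T\Sigma,\hat\gamma)\oplus\R I$, where $Y,\ms n$ are unit timelike and $I$ is unit spacelike. Give it the metric connection
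\[
D_vY=v,\quad D_v\ms n=\hat K(v),\quad D_vw=\hat\nabla_vw+\hat K(v,w)\ms n+\hat\gamma(v,w)Y,\quad DI=0 .
\]
Its curvature $F$ annihilates $Y$ and $I$. Its other components are the Gauss and Codazzi expressions. By the constraints, these are components of an algebraic Weyl tensor whose electric and magnetic parts are $\hat E$ and $\pm\hat B$.

Let $e_i$ be the Gram--Schmidt frame of $\gamma$. Set
\[
Z:=y(Y+I),\qquad Z_0:=\ms n+\mu y^{-1}Z,\qquad Z_i:=D_{e_i}Z,
\]
and define $\uZ$ as before. Then \eqref{frame}--\eqref{parallel} hold on the slice. Here $e^0=0$, $y_0=\mu$, $\omega^i{}_0=K(\cdot,e_i)$, and $\omega^i{}_j$ is the Levi-Civita connection of $\gamma$. Moreover, $F=\frac12W^{ab}\Xi_{ab}$, where $yQ_{ij}=(\hat E\pm \mathrm i\hat B)(e_i,e_j)$.

In particular, $\ip{FZ_a}{Z^b}=yW^b{}_a$ is bounded. The map $P\mapsto e_a^\flat\wedge P^b+P_a\wedge e^b$ is injective in dimension three, so $P$ is bounded by \eqref{structure}. Then $\rho$ is bounded by the first identity in \eqref{parallel}. Thus $y\rho$, $yP$ and $yQ$ all vanish on $\pd\Sigma$. We now apply (F1) successively to the second identity in \eqref{parallel}, to the first, and to \eqref{structure}. This shows that $\rho$, $P$ and $Q$ differ from their AdS values by $O(\|\mc S\|_{s+4})$ in $H^{s+3}$, $H^{s+2}$ and $H^{s+1}$, respectively.

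Identify the bundle with $\R^{2,4}$ by sending $(Z,Z_a,\uZ)$ to the corresponding frame for $A=0$. The connection becomes $d+a'$, and the parallel section becomes a unit vector $I'$ with $\ip{I'}Z=y$. We have $\|a'\|_{H^{s+2}}+\|I'-I\|_{H^{s+3}}\lesssim\|\mc S\|_{s+4}$.

It remains to move $I'$ to $I$ while fixing $Z$. The vector
\[
w:=I-y(0,0,x)+Z+2\pd_tZ
\]
satisfies $\ip wZ=0$, $\ip ww<0$ and $\ip wI>0$. Let $\tau_v$ denote the reflection along a non-null vector $v$. Since $I-\tau_wI$ is a nonzero multiple of $w$, the isometry $G:=\tau_w\circ\tau_{I'-\tau_wI}$ depends smoothly on $I'$ near $I$, and $G=1$ when $I'=I$. It fixes $Z$ and maps $I'$ to $I$. The gauge transform of $a'$ by $G$ gives the required state; $Q$ changes only by the Lorentz transformation that $G$ induces on $Z^\perp/\R Z$.

ii) For $a$ small in $H^m$, let $Q:=[1+\mc R(\mc D_a-\dv)]^{-1}q$. Then $\Pi Q=q$ and $\mc D_aQ=0$. The contraction principle gives a solution of
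\[
a=\mc P\big(\mc W(a,Q)-a\wedge a\big)
\]
with the stated bounds. By (F2), $\Omega=da+a\wedge a-\mc W(a,Q)$ satisfies $\Omega=\mc Pd\Omega$. From $D\Omega=-D\mc W$ and Proposition \ref{P.id} i), we get $\|d\Omega\|_{L^2}\lesssim\|q\|_{H^m}\|\Omega\|_{L^2}$. Hence $\Omega=0$.

Taking $A(\pd_t)=0$, the forms \eqref{induced} are as in Definition \ref{D.data}, with $\gamma=g|_{T\Sigma}$, $\mu=n_0(y)$ and $K(v,w)=\ip{D_v(D_{n_0}Z)}{D_wZ}$. The Gauss and Codazzi identities used in i) show that they are admissible.
\end{proof}

\section{The Multiplier Inequality}\label{S.mult}

From now until the proof of Theorem \ref{T.sharp}, we fix $T>\pi$. In this section, $g$ is a Lorentzian metric on $\mc M$, with Levi-Civita connection $\nabla$, such that
\begin{equation}\label{umbilic}
\|g-g_0\|_{C^3(\mc M)}\leq\ep,\qquad \nabla^2y|_{T\Gamma}\text{ is a pointwise multiple of }g|_{T\Gamma}.
\end{equation}
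The second condition says that $\Gamma$ is umbilic, and it is conformally invariant.

Frequency localization will enlarge supports slightly. We therefore take a parameter $0<\delta\leq\frac12$, put $r:=y+\delta$, and work in $\{y\geq-\delta/2\}$. There $|y|\leq r$ and $\delta\leq2r$. All constants below are independent of $\delta$.

\subsection{A Preliminary Identity}

For $g_0$ we have $\nabla^2y=-y\sigma$. So \eqref{umbilic} gives
\begin{equation}\label{hessian}
\nabla^2y=-y\sigma+\lambda g+dy\otimes\beta+\beta\otimes dy+O(\ep|y|),
\end{equation}
where the function $\lambda$ and the one-form $\beta$ are $O(\ep)$ in $C^2$. Indeed, choose $\lambda,\beta$ so that equality holds on $\Gamma$, and extend them to $\mc M$. With $c:=\pi/T<1$ and $\theta:=\sin ct$, define
\[
V:=-\frac{\theta^2}r\nabla y+\theta\theta'\nabla t,\qquad z:=\theta^2\Big(\frac\lambda r-\frac{1+c^2}2\Big),\qquad w:=\frac12\dv_gV+z .
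\]
For real $\psi$, put $S\psi:=V\psi+w\psi$. The usual multiplier identity (compare \cite[Proposition 3.1]{ESV}) reads
\begin{equation}\label{identity}
-\Box_g\psi\,S\psi+\dv_g\ms P=\nabla V(\nabla\psi,\nabla\psi)+z\,g(\nabla\psi,\nabla\psi)-\tfrac12\Box_gw\,\psi^2,
\end{equation}
where $\ms P:=S\psi\,\nabla\psi-\frac12g(\nabla\psi,\nabla\psi)V-\frac12\psi^2\nabla w$.

\subsection{Computations for $V$ and $w$}

Set
\[
\ms m:=g(\nabla y,\nabla y),\qquad p:=\theta r^{-1}g(\nabla y,\nabla\psi)-\theta'g(\nabla t,\nabla\psi),
\]
so that $V\psi=-\theta p$. Integrals are over $\mc M$, with the volume form of $g$.

\begin{lemma}\label{L.mult}
Let $\psi\in H^2(\mc M)$ be real and supported in $\{y\geq-\delta/2\}$. For small $\ep$, the integral of the right-hand side of \eqref{identity} is at least
\begin{equation}\label{lower}
\begin{split}
&\int\Big(\frac1{10}p^2+\frac38\frac{\theta^2\ms m^2}{r^4}\psi^2+\frac{1-c^2}2\theta^2|\pd\psi|^2\Big)\\
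&\qquad-\delta\int\frac{\theta^2}r|X\psi|^2-C\ep\int|\pd\psi|^2-C\int\Big(\frac\theta{r^3}+\frac1{r^2}\Big)\psi^2 .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $V$ and using $\theta''=-c^2\theta$, we obtain
\[
\nabla V(\nabla\psi,\nabla\psi)=p^2-c^2\theta^2g(\nabla t,\nabla\psi)^2+\big(\theta\theta'\nabla^2t-\theta^2r^{-1}\nabla^2y\big)(\nabla\psi,\nabla\psi).
\]
Insert \eqref{hessian} and $\nabla^2t=O(\ep)$. The term with $\lambda$ is cancelled by $z$. The term with $\beta$ is harmless, since $\theta r^{-1}|g(\nabla y,\nabla\psi)|\lesssim|p|+|\pd\psi|$. As $y/r=1-\delta/r$, the first two terms on the right of \eqref{identity} equal
\begin{equation}\label{first}
p^2+\frac{1-c^2}2\theta^2|\pd\psi|^2-\delta\frac{\theta^2}r|X\psi|^2+O(\ep)(p^2+|\pd\psi|^2).
\end{equation}

Next, with $w_0,w_1$ bounded in $C^2$,
\begin{equation}\label{w}
w=\frac{\theta^2\ms m}{2r^2}+\frac{\theta w_1}r+w_0,\qquad\text{so}\qquad -\frac12\Box_gw=-\frac32\frac{\theta^2\ms m^2}{r^4}+O\Big(\frac\theta{r^3}+\frac1{r^2}\Big).
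\end{equation}
The negative term is controlled by a Hardy inequality. We have
\begin{gather*}
0\leq\Big(p-\frac32\frac{\theta\ms m}{r^2}\psi\Big)^2=p^2+\frac94\frac{\theta^2\ms m^2}{r^4}\psi^2+\frac32\frac{\ms m}{r^2}V(\psi^2),\\
\dv_g\Big(\frac{\ms m}{r^2}V\Big)=3\frac{\theta^2\ms m^2}{r^4}+O\Big(\frac\theta{r^3}+\frac1{r^2}\Big).
\end{gather*}
Since $V=0$ at $t=0,T$, integration by parts gives
\[
\int p^2\geq\frac94\int\frac{\theta^2\ms m^2}{r^4}\psi^2-C\int\Big(\frac\theta{r^3}+\frac1{r^2}\Big)\psi^2 .
\]
Apply this to five sixths of the term $p^2$ in \eqref{first}. As $\frac56\cdot\frac94-\frac32=\frac38$, we obtain \eqref{lower}.
\end{proof}

\subsection{The Main Inequality}

We write $\|\cdot\|$ for the norm of $L^2(\mc M)$.

\begin{proposition}\label{P.mor}
Assume \eqref{umbilic}, with $\ep$ small depending on $T$. Then every $\psi\in H^2(\mc M)$ supported in $\{y\geq-\delta/2\}$ satisfies
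\begin{equation}\label{morawetz}
\|\pd\psi\|\lesssim\|\Box_g\psi\|+\|\psi\|+\delta^{2/3}\|\psi\|^{1/3}\|\psi\|_{L^2H^2}^{2/3}.
\end{equation}
\end{proposition}

\begin{proof}
We may take $\psi$ real. Let $\ms R$ be the right-hand side of \eqref{morawetz}, and set
\[
\ms E:=\sup_t\int_{\Sph^3}(|\pd\psi|^2+\psi^2)+\int\big(p^2+\theta^2r^{-4}\psi^2\big).
\]
By the standard energy inequality, and because $\ms m\geq\frac12$ for $|y|\leq\frac12$, the first line of \eqref{lower} is at least $C^{-1}\ms E-C\ms R^2$. The term $C\ep\int|\pd\psi|^2$ can be absorbed. Call a quantity \emph{negligible} if it is at most $\eta\ms E+C_\eta\ms R^2$ in absolute value, for every $\eta>0$. It suffices to show that all other terms are negligible.

The classical Hardy inequality gives $\int_{\Sph^3}r^{-2}\psi^2\lesssim\ms E$ at each time. Use it where $\theta\leq\eta$, and use $r^{-2}\leq\eta\theta^2r^{-4}+\eta^{-3}$ elsewhere. This shows that $\int r^{-2}\psi^2$ is negligible. By the Cauchy--Schwarz inequality, so is $\int\theta r^{-3}\psi^2$.

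By \eqref{w}, $\|S\psi\|^2\lesssim\ms E$. So $\int\Box_g\psi\,S\psi$ is negligible.

At $t=0,T$ we have $V=0$, $w=O(1)$ and $\nabla w=O(r^{-1})$. Hence
\[
\Big|\int\dv_g\ms P\Big|\lesssim\ms E^{1/2}\sup_t\|\psi(t)\|_{L^2(\Sph^3)}\lesssim\ms E^{3/4}\|\psi\|^{1/2},
\]
which is negligible.

For the remaining term, pass to the volume form of $g_0$ and integrate by parts on $\Sph^3$. Since $\delta|\Delta r^{-1}|\lesssim r^{-2}$,
\[
\delta\int\frac{\theta^2}r|X\psi|^2\lesssim\int\frac{\psi^2}{r^2}+\delta\int\frac{\theta^2}r|\psi||\Delta\psi|\lesssim\int\frac{\psi^2}{r^2}+\delta\,\ms E^{1/4}\|\psi\|^{1/2}\|\psi\|_{L^2H^2}.
\]
The last term is at most $\ms E^{1/4}\ms R^{3/2}$, so it is negligible too. Thus $\ms E\lesssim\ms R^2$.
\end{proof}

\section{Observability}\label{S.obs}

We now apply Proposition \ref{P.mor} to the Bianchi equations. Coefficients are measured in the algebra
\[
\mc Y:=H^s(\mc C)\cap L^\infty H^s(\Sigma)\subset C^9(\mc C).
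\]

\begin{definition}\label{D.op}
A pair $\mc B=(\mc E,\mc D)$ of the form \eqref{bianchi}, with $L_0=\pd_t+b_0^jX_j$ and $L_k=X_k+b_k^jX_j$ real, is an \emph{$\ep$-Bianchi operator} if:
\begin{enumerate}[i)]
\item $\|(b,M-1,c_1,c_2)\|_{\mc Y}\leq\ep$.
\item $\Gamma$ is umbilic for the Lorentzian metric $g_L$ in which the $L_a$ are orthonormal.
\end{enumerate}
\end{definition}

We extend $b,M-1,c_1,c_2$ to $\mc M$ by the fixed extension operator. The formal adjoint is $\mc B^*(\phi,\zeta)=\mc E^*\phi+\mc D^*\zeta$. A \emph{test pair} is an element
\[
u=(\phi,\zeta)\in C^1\big([0,T];\dot H^{1-s}\big)\qquad\text{with}\qquad\mc R^*\phi=0 .
\]
That $u$ is supported in $\mc C$ expresses the vanishing of its boundary observation. The condition $\mc R^*\phi=0$ fixes the gauge. Nothing is assumed at $t=0$ or $t=T$.

\begin{theorem}\label{T.obs}
There are $\ep,C>0$, depending only on $T$ and $s$, such that
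\begin{equation}\label{obs}
\|u\|_{L^2H^{-s}}\leq C\|\mc B^*u\|_{L^2H^{-s}}
\end{equation}
for every $\ep$-Bianchi operator $\mc B$ and every test pair $u$.
\end{theorem}

\subsection{The High-Frequency Estimate}

\begin{lemma}\label{L.high}
For small $\ep$, every test pair satisfies
\begin{equation}\label{weak}
\|u\|_{L^2H^{-s}}\lesssim\|\mc B^*u\|_{L^2H^{-s}}+\|\phi\|_{L^2H^{-s-1}} .
\end{equation}
\end{lemma}

\begin{proof}
The difference $\mc V:=\mc B-\mc B_0$ is a spatial first-order operator whose coefficients are $O(\ep)$ in $\mc Y$.

\smallskip\noindent\emph{Step 1: Reduction to $\mc K\phi$.}
We have
\[
\mc B^*u=-\pd_t\phi+\mathrm i\curl\phi+\dv^*\zeta+\mc V^*u,\qquad \|\mc V^*u\|_{H^{-s-1}}\lesssim\ep\|u\|_{H^{-s}} .
\]
Apply $\mc R^*:\dot H^{-s-1}\to\dot H^{-s}$. It annihilates $\pd_t\phi$, and $\mc R^*\dv^*=1$. So $\zeta$ is controlled by $\phi$ and $\mc B^*u$. With Lemma \ref{L.alg} iv), this gives
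\begin{equation}\label{step1}
\|u\|_{L^2H^{-s}}\lesssim\|\mc B^*u\|_{L^2H^{-s}}+\|\mc K\phi\|_{L^2H^{-s-3}} .
\end{equation}

\smallskip\noindent\emph{Step 2: Frequency localization.}
Let $\Lambda:=(1-\Delta)^{1/2}$. Take a dyadic partition of unity $1=\sum_h\Delta_h$, where $h=2^{-j}$ with $j\geq0$, and $\Delta_h$ is a fixed function in $C_c^\infty(\frac12,2)$ of $h\Lambda$. These operators commute with $\mc B_0^*$ and $\mc K$. Put
\[
v:=\Lambda^{-s}u,\qquad v_h=(\phi_h,\zeta_h):=\Delta_hv,\qquad \|f\|_{(m)}:=\sum_{|\alpha|\leq m}\|(hX)^\alpha f\| .
\]
As $s$ is even, $\Lambda^s$ is a differential operator. By the Leibniz rule, $[\Lambda^s,\mc V]:H^s\to L^2$ has norm $O(\ep)$. Taking adjoints,
\[
\|\mc B^*v\|\lesssim\|\mc B^*u\|_{L^2H^{-s}}+\ep\|v\| .
\]
Next, $\mc B^*v_h=\Delta_h\mc B^*v+[\mc V^*,\Delta_h]v$, and for $|\alpha|\leq5$,
\[
(hX)^\alpha[\mc V^*,\Delta_h]v=[\mc V^*,(hX)^\alpha\Delta_h]v+[(hX)^\alpha,\mc V^*]v_h .
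\]
The last term has norm $O(\ep\|v_h\|)$. For the other, recall that the commutator of a Lipschitz function with a pseudodifferential operator of class $\Psi^1_{1,0}$ is bounded on $L^2$ \cite{CM}. So the commutator of $\mc V^*$ with an operator in a bounded subset of $\Psi^0_{1,0}$ has norm $O(\ep)$ on $L^2$. We apply this to $\sum_h\pm(hX)^\alpha\Delta_h$ and average over the signs. It follows that the numbers
\[
N_h:=\|\mc B^*v_h\|_{(5)}+\ep\|v_h\|+h\|v\|
\]
satisfy, for any $h_0\leq\frac14$,
\begin{equation}\label{sumN}
\sum_{h\leq h_0}N_h^2\lesssim\|\mc B^*u\|_{L^2H^{-s}}^2+(\ep+h_0)^2\|v\|^2 .
\end{equation}

Fix $h\leq\frac14$ and put $\delta:=h^{3/4}$. Let $\chi_h$ be a cutoff at scale $\delta$ that equals $1$ for $y\geq-\delta/4$ and $0$ for $y\leq-\delta/2$. The kernel of $\Delta_h\Lambda^{-s}$ and its derivatives are $O(h^\infty)$ at distances $\geq\delta/4$ from the diagonal. Since $u$ is supported in $\mc C$, all spatial derivatives of $v_h$ are $O(h^\infty\|v\|)$ in $L^2(\{y\leq-\delta/4\})$.

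Given a polynomial in the $X_k$, a subscript $L$ denotes the operator obtained by substituting $L_k$ for $X_k$. Put $\varphi:=\chi_h(M^*)^{-1}\phi_h$. Computing $-\chi_h(M^*)^{-1}\mc B^*v_h$ from \eqref{bianchi}, with $S_k^*=-S_k$, we find
\begin{equation}\label{localized}
\big\|(L_0-\mathrm i\curl_L)\varphi-(\dv^*)_L(\chi_h\zeta_h)\big\|_{(5)}\lesssim N_h .
\end{equation}

\smallskip\noindent\emph{Step 3: Removing the gauge.}
Consider the spatial operators
\[
[L_0,\mc K_L],\qquad[\curl_L,\mc K_L],\qquad\mc K_L(\dv^*)_L,\qquad\dv_L\mc K_L .
\]
The first has order at most three. So do the others, because their fourth-order symbols are obtained by a linear substitution from those for $b=0$, which vanish by Lemma \ref{L.alg} i). All four operators vanish when $b=0$, so their coefficients are $O(\ep)$ in $C^2$. Therefore, by \eqref{localized}, the field $\psi_0:=h^3e^{2\mathrm it}\mc K_L\varphi$ satisfies
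\[
\|f_0\|_{(2)}+\|\dv_L\psi_0\|_{(2)}\lesssim N_h,\qquad f_0:=(L_0-\mathrm i\curl_L-2\mathrm i)\psi_0 .
\]

We have no bound for $\pd_tf_0$, so we make a small correction. Let
\[
\psi_1(t):=\int_0^te^{-(t-t')/h}f_0(t')\,dt',\qquad\psi:=\psi_0-\psi_1 .
\]
Then $\pd_t\psi_1=f_0-h^{-1}\psi_1$ and $\|\psi_1\|_{(2)}+h\|\pd_t\psi_1\|_{(2)}\lesssim hN_h$. Writing $L_0-\mathrm i\curl_L-2\mathrm i=\pd_t+\mc A$ with $\mc A$ spatial, we obtain
\[
(\pd_t+\mc A)\psi=f_1:=(h^{-1}-\mc A)\psi_1,
\]
and
\begin{equation}\label{sources}
\|f_1\|+h\|\pd f_1\|+\|\dv_L\psi\|_{(1)}\lesssim N_h,\qquad\|\psi\|_{(2)}\lesssim\|v_h\|+hN_h .
\end{equation}
In particular $\psi\in H^2(\mc M)$, and $\psi$ is supported in $\{y\geq-\delta/2\}$.

\smallskip\noindent\emph{Step 4: The wave equation.}
Apply $L_0+\mathrm i(\curl_L+2)$ to the equation for $\psi$. As in Step 3, the identity of Lemma \ref{L.alg} ii) holds for the $L_k$ up to a first-order operator with coefficients $O(\ep)$. The operators $[L_0,\curl_L]$ and $\Box_{g_L}+L_0^2-L_kL_k$ are also of this kind. Thus each component of $\psi$ obeys
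\[
\|\Box_{g_L}\psi\|\lesssim h^{-1}N_h+\ep\|\pd\psi\|+\|\psi\| .
\]
Apply Proposition \ref{P.mor} to the components, and multiply by $h$. Since $h\,\delta^{2/3}h^{-4/3}=h^{1/6}$, \eqref{sources} gives
\[
h\|\pd\psi\|\lesssim N_h+h^{1/6}\|v_h\| .
\]
Moreover $\|\psi-h^3e^{2\mathrm it}\mc K\phi_h\|_{(1)}\lesssim N_h$, and $\mc K\phi_h$ has frequency comparable to $h^{-1}$. Hence
\[
h^3\|\mc K\phi_h\|\lesssim N_h+h^{1/6}\|v_h\| .
\]
Square, sum over $h\leq h_0$ using \eqref{sumN}, and estimate the lower frequencies trivially:
\[
\|\mc K\phi\|_{L^2H^{-s-3}}\lesssim\|\mc B^*u\|_{L^2H^{-s}}+(\ep+h_0^{1/6})\|u\|_{L^2H^{-s}}+h_0^{-1}\|\phi\|_{L^2H^{-s-1}} .
\]
For small $\ep$ and $h_0$, this and \eqref{step1} prove \eqref{weak}.
\end{proof}

\subsection{Completion of the Proof}

We remove the last term of \eqref{weak} by compactness and uniqueness, as in \cite{BLR}. Suppose Theorem \ref{T.obs} is false. Then there are $\ep_n$-Bianchi operators $\mc B^{(n)}$ with $\ep_n\to0$, and test pairs with
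\[
\|u_n\|_{L^2H^{-s}}=1,\qquad\|\mc B^{(n)*}u_n\|_{L^2H^{-s}}\to0 .
\]
It follows that $\mc B_0^*u_n\to0$ in $L^2H^{-s-1}$, and so $\pd_t\phi_n$ is bounded in that space. By the Aubin--Lions lemma, along a subsequence $u_n\rightharpoonup u=(\phi,\zeta)$ in $L^2\dot H^{-s}$ and $\phi_n\to\phi$ in $L^2H^{-s-1}$. Then $\mc B_0^*u=0$ and $\mc R^*\phi=0$, and $\phi\neq0$ by \eqref{weak}.

By Lemma \ref{L.alg} i) and ii), the field $\psi:=e^{2\mathrm it}\mc K\phi$ solves
\[
\pd_t^2\psi=(\Delta-1)\psi\qquad\text{on }(0,T)\times\Sph^3,
\]
and it is supported in $\{y\geq0\}$. Spherical harmonics of degree $n$ have parity $(-1)^n$ and frequency $n+1$. Hence $\psi(t+\pi,x)=-\psi(t,-x)$. So for $0<t<T-\pi$, the distribution $\psi$ is supported in $\{y=0\}$. This hypersurface is noncharacteristic, so $\psi$ vanishes for these times, and therefore for all times. Lemma \ref{L.alg} iv) now gives $\phi=0$, a contradiction. \qed

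\subsection{The Linear Control Problem}

\begin{proposition}\label{P.lin}
There are $\ep,C_0>0$ with the following property. For every $\ep$-Bianchi operator and all $Q^0,Q^1\in H^{s+1}(\Sigma;\mathbb E)$, there is $Q\in H^s(\mc C;\mathbb E)$ with
\begin{equation}\label{linear}
\mc DQ=0,\qquad\Pi\mc EQ=0,\qquad\Pi Q(0)=\Pi Q^0,\qquad\Pi Q(T)=\Pi Q^1,
\end{equation}
and $\|Q\|_{H^s(\mc C)}\leq C_0(\|Q^0\|_{H^{s+1}}+\|Q^1\|_{H^{s+1}})$.
\end{proposition}

\begin{proof}
Let $\bar Q:=(1-t/T)Q^0+(t/T)Q^1$, so that $\mc B\bar Q\in L^2H^s$. By \eqref{obs} and the Hahn--Banach theorem, there is $Q'\in L^2H^s(\Sigma)$, with norm at most $C\|\mc B\bar Q\|_{L^2H^s}$, such that
\[
\int_0^T\big(\ip{Q'}{\mc B^*u}+\ip{\mc B\bar Q}u\big)\,dt=0
\]
for all test pairs $u$. Put $Q:=\bar Q+Q'$. The pairs $(0,\zeta)$ give $\mc DQ=0$. The pairs $(\Pi^*\phi,0)$ are test pairs for every $\phi\in C^1([0,T];\dot H^{1-s})$. They give
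\begin{equation}\label{dtPi}
\pd_t\Pi Q=-\Pi(\mc E-\pd_t)Q,
\end{equation}
together with $\Pi Q'(0)=\Pi Q'(T)=0$.

It remains to estimate time derivatives. Let $\mc H_j^m$ be the space of fields with $\pd_t^iQ\in L^2H^{m-i}(\Sigma)$ for $0\leq i\leq j$. By the Leibniz rule and Sobolev multiplication, a spatial first-order operator with coefficients in $\mc Y$ maps $\mc H_j^s$ boundedly to $\mc H_j^{s-1}$, for $0\leq j\leq s$. So $\mc I:=1+\mc R(\mc D-\dv)$ is invertible on each $\mc H_j^s$ by a Neumann series. The equation $\mc DQ=0$ gives $Q=\mc I^{-1}\Pi Q$.

If $Q\in\mc H_j^s$ with $j<s$, then $\Pi Q\in\mc H_{j+1}^s$ by \eqref{dtPi}, and hence $Q\in\mc H_{j+1}^s$. By induction, $Q\in\mc H_s^s=H^s(\mc C)$, with the stated bound.
\end{proof}

\section{Controllability}\label{S.control}

We can now state the precise form of the main result.

\begin{theorem}\label{T.control}
Let $T>\pi$. Let $(a^0,Q^0)$ and $(a^1,Q^1)$ be states at times $0$ and $T$, and suppose that
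\[
\eta:=\|(a^0,Q^0)\|_{H^{s+1}}+\|(a^1,Q^1)\|_{H^{s+1}}
\]
is small, depending on $T$ and $s$. Then there is $(A,Q)$ with $\|(A,Q)\|_{H^s(\mc C)}\lesssim\eta$ such that:
\begin{enumerate}[i)]
\item $\Omega=0$ and $\mc B_AQ=0$ on $\mc C$.
\item $(A,Q)$ restricts to the given states at $t=0$ and $t=T$.
\item $A(\pd_t)=0$ near $t=0$ and $t=T$.
\end{enumerate}
\end{theorem}

Theorem \ref{T.main} follows from this, Proposition \ref{P.data} i), Proposition \ref{P.id} iii) and \eqref{induced}.

\subsection{Restoring Umbilicity}

Let $\mc X\subset\mc Y$ be the Hilbert space with norm
\[
\|A\|_{\mc X}^2:=\|A\|_{H^s(\mc C)}^2+\|\pd_tA\|_{H^s(\mc C)}^2 .
\]
For a general small $A\in\mc X$, the boundary is not umbilic, so $\mc B_A$ must be modified. Let $\nabla$ be the connection defined by \eqref{frame}, and let $\nabla^g$ be the Levi-Civita connection of $g$. Let $\vartheta$ be the symmetric part of $\nabla^gdy-\nabla dy$, and put
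\[
\ell:=-2\mc G\vartheta,\qquad\tilde g:=g+\ell .
\]
Here $\mc G$ is the operator of (F3), applied to components at each time. Define $\tilde{\mc B}_A=(\tilde{\mc E}_A,\tilde{\mc D}_A)$ by \eqref{bianchi}, with the same $M,c_1,c_2$ as for $\mc B_A$, but with the vector fields \eqref{L} computed from $\tilde g$.

\begin{lemma}\label{L.umb}
If $\|A\|_{\mc X}$ is small, then $\tilde{\mc B}_A$ is a $C\|A\|_{\mc X}$-Bianchi operator. Moreover, for any $Q\in C^1(\mc C)$ and at each time,
\begin{equation}\label{ell}
\|\ell\|_{H^1(\Sigma)}\lesssim\|\Omega\|_{L^2(\Sigma)},\qquad\|\pd_t\ell\|_{L^2(\Sigma)}\lesssim\|\Omega\|_{L^2(\Sigma)}+\|\pd_t\Omega\|_{L^2(\Sigma)} .
\end{equation}
\end{lemma}

\begin{proof}
The difference $\nabla^g-\nabla$ is linear in the torsion. So $\vartheta$ is a linear function of $FZ=\Omega Z$, with coefficients that are smooth in $(t,x,A)$. This gives \eqref{ell}. It also shows that $\vartheta$ and $\pd_t\vartheta$ are $O(\|A\|_{\mc X})$ in $H^{s-1}(\mc C)$. Since $\mc G$ gains one spatial derivative and commutes with $\pd_t$, we get $\|\ell\|_{\mc Y}\lesssim\|A\|_{\mc X}$.

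On $\Gamma$, \eqref{parallel} gives $g(\nabla y,\nabla y)=1$ and $\nabla^gdy=-\rho g+\vartheta$. There we also have $\ell=0$ and $\pd\ell=-2\,dy\otimes\vartheta$. By the formula for the Christoffel symbols,
\[
\nabla^{\tilde g}dy=\nabla^gdy-\vartheta=-\rho\tilde g\qquad\text{on }T\Gamma .
\]
So $\Gamma$ is umbilic for $\tilde g$, and hence for the conformal metric $g_L$.
\end{proof}

\subsection{Proof of Theorem \ref{T.control}}

\emph{Step 1: A fixed point.}
Fix a smooth function $\chi(t)$ that equals $0$ near $t=0$ and $1$ near $t=T$. With $C_1$ to be chosen, let
\[
\mathbb B:=\{(A,Q):\|A\|_{\mc X}\leq C_1\eta,\ \|Q\|_{H^s(\mc C)}\leq C_0\eta\}.
\]
In the weak topology, $\mathbb B$ is compact, convex and metrizable. For $(A,Q)\in\mathbb B$, define
\[
\mc N:=\iota_{\pd_t}\big(\mc W(A,Q)-A\wedge A\big),\qquad\nu:=a^1-a^0-\int_0^T\mc N\,dt,
\]
which are spatial one-forms, and
\begin{equation}\label{Aprime}
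A':=a^0+\int_0^t\mc N\,dt'+d\big(\chi\,\mc P\nu\big).
\end{equation}
Here $d$ is the spacetime differential. By (F2), $\|A'\|_{\mc X}\leq C(\eta+C_0\eta+C_1^2\eta^2)$. This is at most $C_1\eta$ if $C_1$ is large and then $\eta$ is small.

Let $\Phi(A,Q)$ be the set of pairs $(A',Q')\in\mathbb B$, where $A'$ is given by \eqref{Aprime} and $Q'$ solves \eqref{linear} for $\tilde{\mc B}_A$. This set is convex. For small $\eta$ it is nonempty, by Lemma \ref{L.umb} and Proposition \ref{P.lin}.

Weak convergence in $\mathbb B$ implies convergence in $C^3(\mc C)$. It therefore implies convergence of $A'$ in $L^2$ and uniform convergence of the coefficients of $\tilde{\mc B}_A$. As $\Pi$ is bounded on $L^2$, the graph of $\Phi$ is closed. By the Kakutani--Fan--Glicksberg theorem \cite{Gl}, a map on a compact convex subset of a locally convex space, with nonempty convex values in that set and closed graph, has a fixed point. Let $(A,Q)\in\Phi(A,Q)$.

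By \eqref{Aprime}, property iii) holds, $a(0)=a^0$, and $\iota_{\pd_t}\Omega=0$. Also, $\alpha:=a(T)-a^1$ equals $d\mc P\nu-\nu=-\mc Pd\nu$. Since $d\alpha=-d\nu$, we have
\begin{equation}\label{alpha}
\alpha=\mc Pd\alpha .
\end{equation}
In the remaining steps, all norms are over $\Sigma$ at a fixed time.

\smallskip\noindent\emph{Step 2: Propagation of the errors.}
Let $f:=\tilde{\mc E}_AQ$. Since $\Pi f=0$, we have $f=\mc R\dv f$. The coefficients of $\mc B_A-\tilde{\mc B}_A$ are smooth functions of $(t,x,A,\ell)$ that vanish for $\ell=0$. Therefore
\begin{equation}\label{defect}
\mc B_AQ=(f,0)+\ms e,\qquad|\ms e|\lesssim\eta|\ell|,\qquad|\pd\ms e|\lesssim\eta(|\ell|+|\pd\ell|).
\end{equation}
Because $\iota_{\pd_t}\Omega=0$, we have $\pd_t\Omega=\iota_{\pd_t}d\Omega$. The identity $D\Omega=-D\mc W$, Proposition \ref{P.id} i), \eqref{ell} and \eqref{defect} give
\[
\|\pd_t\Omega\|_{L^2}\lesssim\|\Omega\|_{L^2}+\|f\|_{L^2}.
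\]
In the same way, Proposition \ref{P.id} ii) gives
\[
\|f\|_{H^1}\lesssim\|\dv f\|_{L^2}\lesssim\eta\big(\|f\|_{H^1}+\|\Omega\|_{L^2}+\|\pd_t\Omega\|_{L^2}\big).
\]
For small $\eta$, these combine to
\begin{equation}\label{gronwall}
\|f\|_{H^1}+\|\pd_t\Omega\|_{L^2}\lesssim\|\Omega\|_{L^2}.
\end{equation}

\smallskip\noindent\emph{Step 3: The initial state.}
Let $q:=Q(0)-Q^0$. Then $q=\mc R\dv q$ by \eqref{linear}. Since $\mc D_{a^0}Q^0=0$, \eqref{defect} gives $|\mc D_{a^0}q|\lesssim\eta|\ell(0)|$. Since $(a^0,Q^0)$ is a state, $\Omega(0)=-\mc W(a^0,q)$. Thus, by \eqref{ell},
\[
\|q\|_{H^1}\lesssim\|\dv q\|_{L^2}\lesssim\eta\big(\|q\|_{H^1}+\|\Omega(0)\|_{L^2}\big)\lesssim\eta\|q\|_{H^1}.
\]
So $q=0$ and $\Omega(0)=0$. By \eqref{gronwall} and Gr\"onwall's inequality, $\Omega=0$ and $f=0$ on $\mc C$. Then $\ell=0$ by \eqref{ell}, and $\mc B_AQ=0$ by \eqref{defect}.

\smallskip\noindent\emph{Step 4: The final state.}
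Now let $q:=Q(T)-Q^1$, so that again $q=\mc R\dv q$. Both $(a(T),Q(T))$ and $(a^1,Q^1)$ are states. Subtracting the equations $\mc D_aQ=0$ for the two gives
\[
\|q\|_{H^1}\lesssim\eta\big(\|q\|_{H^1}+\|\alpha\|_{L^2}\big).
\]
Subtracting the equations of Definition \ref{D.state} and using \eqref{alpha} gives
\[
\|\alpha\|_{L^2}\lesssim\|d\alpha\|_{L^2}\lesssim\|q\|_{L^2}+\eta\|\alpha\|_{L^2}.
\]
For small $\eta$, we conclude that $\alpha=0$ and $q=0$. \qed

\subsection{Proof of Corollary \ref{C.global}}

Let $O_\tau$ be the rotation of the first two coordinates of $\R^{2,4}$ for which $Z(t+\tau,x)=O_\tau Z(t,x)$. The transformation
\[
(A,Q)(t)\mapsto\big(O_\tau A(t-\tau)O_\tau^{-1},\,Q(t-\tau)\big)
\]
preserves the equations and translates the metric in time. So Proposition \ref{P.data} and Theorem \ref{T.control} apply on every slab $[jT,(j+1)T]\times\Sigma$, with the same constants.

Choose a state at time $jT$ that induces $\mc S_j$, and join consecutive states. Near $t=jT$, the solutions on both sides satisfy
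\[
A(\pd_t)=0,\qquad\pd_ta=\iota_{\pd_t}\mc W(A,Q),\qquad\mc E_AQ=0 .
\]
These equations determine the time derivatives of order at most $s-1$ from the state. The traces therefore match, and the concatenation belongs to $H^s_{\mathrm{loc}}$.

If $\mc S_j$ is the AdS data set for all $j\neq0$, take $(A,Q)=0$ for $|t|\geq T$. If all the $\mc S_j$ coincide, use translates of a single slab. \qed

\subsection{Proof of Theorem \ref{T.sharp}}

Let $T<\pi$, and let $o\in\Sigma$ be the pole $y=1$. Given a metric $\hat g$, follow the future unit normal geodesic from $(0,o)$ for proper time $T/2$, and call its endpoint $p_*$. For AdS, $p_*=(T/2,o)$.

The distance from $o$ to $\pd\Sigma$ is $\pi/2>T/2$. So if $\|g-g_0\|_{C^2(\mc C)}$ is small, $p_*$ lies in the interior of the Cauchy developments of both $\{t=0,\,y>0\}$ and $\{t=T,\,y>0\}$. Recall that all globally hyperbolic vacuum developments of a data set embed in one maximal development \cite{CBG}. If the final data are those of AdS, the Weyl tensor must therefore vanish at $p_*$. By the same theorem, whether it vanishes at $p_*$ depends only on the initial data. It suffices to find small data for which it does not.

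Let $q\in\mathbb E$ be a nonzero constant. By \eqref{divcurl}, $\dv q=0$ and $\curl q=-3q$. For small $\lambda>0$, apply Proposition \ref{P.data} ii) to $\lambda q$; we may assume $m\geq s+4$. This gives a state with $Q^0=\lambda q+O(\lambda^2)$, which induces admissible data with $\|\mc S_0\|_m\lesssim\lambda$. Theorem \ref{T.control}, with time $2\pi$ and final state zero, provides a solution $(A,Q)$ of size $O(\lambda)$ starting from it. Hence
\[
(\pd_t-\mathrm i\curl)Q=O(\lambda^2)\qquad\text{in }C^3 .
\]
This system is symmetric hyperbolic, with propagation speed at most $1$. Local energy estimates give $Q=\lambda e^{-3\mathrm it}q+O(\lambda^2)$ on a fixed neighborhood of $(T/2,o)$. For small $\lambda$, this neighborhood contains $p_*$, and so the Weyl tensor does not vanish there. \qed

\end{document}
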